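\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{mathpazo}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs,dsfont}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathds{1}}
\renewcommand{\L}{\mathscr{L}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\rest}{\llcorner}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
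\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}

\title[Allen--Cahn flow with boundary and Plateau's problem]
{The Allen--Cahn flow for interfaces with boundary and Morse theory for Plateau's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the half-line solution of Badran, del Pino and Guaraco is a barrier for all bounded entire Allen--Cahn sections, in every dimension. As a consequence, a diffuse interface cannot pull on its prescribed boundary harder than a single sheet does. In the first part of the paper we use this sharp bound to prove a boundary version of Ilmanen's theorem: for an arbitrary smooth boundary, and through all singularities, the Allen--Cahn flow of sections converges subsequentially to a standard Brakke flow with boundary in the sense of White.

In the second part we apply the flow to Plateau's problem. We prove the strong Morse inequalities for the embedded minimal hypersurfaces, of all topological types, which span a generic boundary lying on a strictly mean-convex domain of $\R^n$, $3\le n\le 7$. The same holds for generic Jordan curves in $\R^3$ of total curvature less than $4\pi$.
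\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For small $\eps$, a solution of the Allen--Cahn equation
\begin{equation}\label{eq:AC}
    \partial_tu=\Delta u-\eps^{-2}W'(u),\qquad W(s)=\tfrac14(1-s^2)^2,
\end{equation}
is typically close to $\pm1$ outside a layer of width $\eps$. The equation is a gradient flow of the energy
\begin{equation}\label{eq:energy}
    E_\eps(u)\coloneqq\frac1\sigma\int\eps\frac{|\nabla u|^2}{2}+\frac{W(u)}{\eps},
    \qquad \sigma\coloneqq\int_{-1}^1\sqrt{2W},
\end{equation}
which we normalise so that it approximates the area of the layer. For layers without boundary, the limit $\eps\to0$ is understood under nothing more than an energy bound. Critical points converge to stationary integral varifolds \cite{HT}, and flows converge to integral Brakke flows \cite{Ilm,Son,Ton}. These theorems are what allow one to use the elementary variational theory of $E_\eps$ in the study of area.

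This paper concerns layers that end on a prescribed submanifold. We identify the boundary condition satisfied by their limits, for critical points and for flows, and we deduce a Morse theory for embedded solutions of Plateau's problem.

\subsection{The line bundle framework}

Let $\Gamma\subset\R^n$ be a smooth closed submanifold of codimension two, and let $\L\to\R^n\setminus\Gamma$ be the flat real line bundle whose sections change sign after one turn around $\Gamma$. Since $W$ is even, \eqref{eq:AC} and \eqref{eq:energy} make sense for sections of $\L$, and the nodal set of any section spans $\Gamma$. This model is due to Fr\"ohlich and Struwe \cite{FS}.

Guaraco and Lynch \cite{GL} proved that critical sections of bounded energy converge to integral varifolds which are stationary for deformations preserving $\Gamma$. They obtained boundary regularity for limits of \emph{minimisers}, when $n=3$ or $\Gamma$ lies on a strictly convex hypersurface. Badran, del Pino and Guaraco \cite{BdPG} studied the planar solution $U$ whose nodal set is a half-line, developed its linear theory, and used it to construct sections concentrating on segments. Among the directions they propose are classification results for $U$, Plateau problems in higher dimensions, and the line bundle flow.

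Stationarity for deformations preserving $\Gamma$ puts no restriction on the force exerted on $\Gamma$. For instance, it is satisfied by three copies of a Plateau solution. The natural boundary condition for an integral varifold $\mu$ with mean curvature $\vec H$ is stronger:
\begin{equation}\label{eq:force}
    \left|\int\bigl(\Div_\mu Y+\vec H\cdot Y\bigr)\,d\mu\right|
    \le\int_\Gamma|Y^\perp|\,d\Hm^{n-2}
\end{equation}
for all compactly supported $C^1$ vector fields $Y$, where $Y^\perp$ is the component normal to $\Gamma$. It says that the conormals of the sheets meeting along $\Gamma$ add up to a vector of length at most one. This is the strong stationarity of Ekholm, White and Wienholtz \cite{EWW}, and it is the boundary condition in White's theory of mean curvature flow with boundary \cite{W21}. The constant one is essential to the regularity theorems of both papers.

\subsection{The model solution as a barrier}

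Let $\Gamma_0=\{0\}\times\R^{n-2}$, with cylindrical coordinates $(r,\theta,y)$. Sections over $\R^n\setminus\Gamma_0$ are functions which change sign when $\theta$ increases by $2\pi$. We normalise the model solution so that $U(r,\theta)>0$ for $0<\theta<2\pi$.

\medskip
\noindent\textbf{Theorem A.} \emph{Let $n\ge2$, and let $v$ be a bounded section solving \eqref{eq:AC} with $\eps=1$ on $(\R^n\setminus\Gamma_0)\times\R$. Then
\[
    |v(r,\theta+\alpha,y,t)-v(r,\theta-\alpha,y,t)|\le2U(r,\alpha)
    \qquad\text{for }0<\alpha<2\pi .
\]
In particular $|v|\le U(r,\pi)$. If equality holds at one point, then $v$ is a rotation of $\pm U$ about $\Gamma_0$.}
\medskip

Nothing is assumed about the energy, the stability or the nodal set of $v$. Modica's gradient bound \cite{Mod}, on which the interior theory rests, fails near $\Gamma_0$ \cite{GL}, and Theorem A is a substitute for it. Its meaning is the following. A section which behaves like $a\,r^{1/2}\sin(\theta/2)$ pulls on $\Gamma_0$ with force $\pi a^2/4$ per unit area. For $U$ this force equals the surface tension $\sigma$, and by Theorem A no solution has a larger coefficient; see Proposition \ref{prop:force}.

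\subsection{Mean curvature flow with boundary}

A \emph{standard Brakke flow with boundary $\Gamma$} \cite{W21} is an integral Brakke flow which, for almost every time, satisfies \eqref{eq:force} and has mod $2$ boundary $\Gamma$, and which is smooth wherever it has a flat tangent flow of multiplicity one; see Definition \ref{def:flow}. Given a smooth compact embedded hypersurface $M$ with $\partial M=\Gamma$, let $\one_M$ be a unit section which is parallel away from $M$ and changes sign across it. Let $H(s)=\tanh(s/\sqrt2)$.

\medskip
\noindent\textbf{Theorem B.} \emph{Let $n\ge2$, and let $u_\eps$ be the bounded solution of \eqref{eq:AC} with initial value $H(\dist(\cdot,M)/\eps)\one_M$. Every sequence $\eps\to0$ has a subsequence along which the energy measures of $u_\eps(t)$ converge, for all $t\ge0$, to a standard Brakke flow with boundary $\Gamma$ starting from $M$.}

\emph{If $M$ lies in a compact domain $N$ with smooth strictly mean-convex boundary and $\Gamma\subset\partial N$, then the limit flow is smooth, with multiplicity one, near $\Gamma$ at all positive times.}
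\medskip

Theorem \ref{thm:flow} is a local version which needs only bounds on the solutions and on their energies. The convergence statement makes no geometric assumption on $\Gamma$, so it covers flows which become singular at the boundary, as some do \cite{W22}. White constructed standard flows by elliptic regularisation. For the scalar equation with Dirichlet conditions, a varifold limit was obtained in \cite{GOT} under hypotheses on the discrepancy up to the boundary.

For critical points we obtain the following strengthening of \cite{GL}.

\medskip
\noindent\textbf{Theorem C.} \emph{Let $n\ge3$. For small $\eps$, every bounded critical section of finite energy on $\R^n\setminus\Gamma$ satisfies $E_\eps(u)\le C(\Gamma)$. Every limit varifold of such sections satisfies \eqref{eq:force} with $\vec H=0$ and has mod $2$ boundary $\Gamma$. If $\Gamma$ lies on the boundary of a smooth uniformly convex body, then near $\Gamma$ the limit is a smooth hypersurface with boundary $\Gamma$ and multiplicity one.}
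\medskip

Here no minimising property, stability or index bound is required.

\subsection{Morse theory for Plateau's problem}

Let $3\le n\le7$, and let $N\subset\R^n$ be a compact connected domain with smooth strictly mean-convex boundary. We consider two situations:
\begin{enumerate}[label=(\Roman*)]
    \item $\Gamma\subset\partial N$, and $\Gamma$ is null-homologous mod $2$ in $N$;
    \item $n=3$, $N$ is a ball containing $\Gamma$, and the radial projection of $\Gamma$ from each of its own points onto the unit sphere has length less than $3\pi$.
\end{enumerate}
Case (II) includes all Jordan curves of total curvature less than $4\pi$ \cite[Theorem 1.1]{EWW}. By a \emph{Plateau solution} we mean a compact smoothly embedded minimal hypersurface $\Sigma\subset N$ with $\partial\Sigma=\Gamma$. It may be disconnected or non-orientable. When $N$ is convex, the inclusion $\Sigma\subset N$ and the homological condition are automatic. Morse index and nondegeneracy refer to normal variations vanishing on $\Gamma$.

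\medskip
\noindent\textbf{Theorem D.} \emph{Assume {\rm(I)} or {\rm(II)}, and let $m_j$ be the number of Plateau solutions of Morse index $j$. If all Plateau solutions of index at most $k$ are nondegenerate, then $m_0,\dots,m_k$ are finite and
\[
    m_k-m_{k-1}+\dots+(-1)^km_0\ \ge\ (-1)^k .
\]}

Conditions (I) and (II) persist under small perturbations of the pair $(N,\Gamma)$, and for a generic $\Gamma$ the nondegeneracy hypothesis holds for all $k$ \cite{W87}. Thus generically $m_1\ge m_0-1$, $m_2\ge m_1-m_0+1$, and so on. If moreover the total number of solutions is finite, then $\sum(-1)^jm_j=1$.

The search for such inequalities goes back to Morse and Tompkins \cite{MT} and Shiffman \cite{Shi}. For parametrised two-dimensional surfaces, a Morse theory was developed by Struwe \cite{Str} for discs and by Jost and Struwe \cite{JS} for varying topological type. For embedded surfaces in mean-convex domains of $\R^3$, degree theory gives a signed count in each genus \cite{W89}. For hypersurfaces, De Lellis and Ramic \cite{DLR} and Montezuma \cite{Mon} proved mountain pass theorems under convexity assumptions; these correspond to $k=1$. Marques, Montezuma and Neves \cite{MMN} proved the strong Morse inequalities for closed hypersurfaces, using Almgren--Pitts theory. To our knowledge, Theorem D is the first full set of Morse inequalities for Plateau's problem that is valid beyond surfaces.

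\subsection{Key ideas and organisation of the paper}

Theorem A is proved in Section \ref{sec:barrier}. Two sections cannot be compared, because the fibres of $\L$ are not ordered. However, the odd part of a section under a reflection fixing $\Gamma_0$ is an ordinary function on the complement of a half-hyperplane. It vanishes on that half-hyperplane, and its absolute value is a subsolution. It can therefore be compared with $U$, by an argument in the spirit of \cite{BO}. The result is a nonlinear relative of Beurling's projection theorem (see \cite{Bae}), and the use of reflections resembles the modulus of continuity estimates of \cite{AC}.

Theorems B and C are proved in Section \ref{sec:flow}. We cut off the stress tensor at distance $\delta\eps$ from $\Gamma$ and let first $\eps$ and then $\delta$ tend to zero. Theorem A bounds the resulting flux at each point of $\Gamma$, whatever the solution looks like at scale $\eps$. This gives \eqref{eq:force}, which in turn prevents energy from concentrating on $\Gamma$.

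For Theorem D we apply Conley's index theory to the flow \eqref{eq:AC} with $\eps$ fixed. In Section \ref{sec:prelim} we show that critical sections of bounded index converge to Plateau solutions with multiplicity one. In Section \ref{sec:morse} we reduce the theorem to the statement that the sections near a nondegenerate solution of index $j$ have the Conley index of a $j$-sphere. This is proved in Section \ref{sec:index}. We neither construct nor count these sections, and we never linearise the Allen--Cahn equation. Instead, by the convergence theorem, a short run of the flow carries a whole neighbourhood close to smooth graphs, where the classical second variation applies.

\subsection{Open questions and future directions}

We do not prove Theorem D for an arbitrary boundary. Conditions (I) and (II) enter only through the boundary regularity of limits with bounded index, and the proof applies to any $\Gamma$ for which that holds. For $n\ge4$ some restriction is to be expected, since there are singular mod $2$ minimising cones with flat boundary \cite{GP}. For $n=3$ we do not know whether it holds for a generic knot; compare the question raised in \cite{GL}. We also do not know whether the force bound has a counterpart for abelian Higgs vortices ending on monopoles.

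\subsection{Notation guide}\leavevmode

\begin{center}\small
\begin{tabular}{@{}p{0.22\textwidth}p{0.72\textwidth}@{}}
\textit{Notation}&\textit{Meaning}\\ \hline
$\rho$&The distance to $\Gamma$.\\
$\zeta$&A fixed smooth nondecreasing function, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.\\
$e_\eps$, $\xi_\eps$, $T_\eps$, $\Psi$&Energy density, discrepancy, stress tensor, and the primitive of $\sqrt{2W}$; see \S\ref{ss:sections}.\\
$\chi$, $J_\chi$&A phase and its jump set; see \S\ref{ss:sections}.\\
$\X$, $\Phi_t$&The space of sections and the semiflow; see \S\ref{ss:semiflow}.\\
$\Pc_k$&The set of Plateau solutions of index at most $k$.\\
$h(S)$, $p(S)$&The Conley index of $S$ and its Poincar\'e polynomial; see \S\ref{ss:conley}.
\end{tabular}
\end{center}

\section{Line bundles and weak flows}\label{sec:bundles}

This section fixes the language and states the convergence and regularity theorems that we quote. Let $\Omega\subset\R^n$ be open, and let $\Gamma\subset\Omega$ be a smooth properly embedded submanifold of codimension two. Let $\L\to\Omega\setminus\Gamma$ be a real line bundle with a flat metric connection whose holonomy is $-1$ on small loops around $\Gamma$.

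\subsection{The Allen--Cahn flow of sections}\label{ss:sections}

In a parallel unit frame, a section is a function determined up to sign. Odd functions of a section are sections, while even functions of a section and products of two sections are functions. We set
\[
    e_\eps\coloneqq\eps\frac{|\nabla u|^2}2+\frac{W(u)}\eps,\qquad
    \xi_\eps\coloneqq\eps\frac{|\nabla u|^2}2-\frac{W(u)}\eps,\qquad
    T_\eps\coloneqq e_\eps I-\eps\nabla u\otimes\nabla u,
\]
and we call $\sigma^{-1}e_\eps\,dx$ the energy measure of $u$.

A \emph{solution} is a smooth section solving \eqref{eq:AC} away from $\Gamma$. Since $\Gamma$ has zero capacity, the Caccioppoli inequality with logarithmic cut-offs shows that a bounded solution has $\nabla u\in L^2_{\rm loc}$ across $\Gamma$, and that it may be tested with $H^1$ sections whose support meets $\Gamma$. The $L^2$ theory of the heat equation then gives $\partial_tu,\Delta u\in L^2_{\rm loc}$ across $\Gamma$, and
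\begin{equation}\label{eq:energy-id}
    \frac d{dt}\int\phi\,e_\eps=\int e_\eps\,\partial_t\phi-\eps\phi\,|\partial_tu|^2-\eps\,\partial_tu\,\nabla u\cdot\nabla\phi
\end{equation}
for $C^1$ functions $\phi$ with compact support in $\Omega$. Away from $\Gamma$ we also have
\begin{equation}\label{eq:divT}
    \Div T_\eps=-\eps\,\partial_tu\,\nabla u .
\end{equation}

Let $\Psi(s)\coloneqq\int_0^s\sqrt{2W}$, so that $\Psi(\pm1)=\pm\sigma/2$. Then
\begin{equation}\label{eq:Psi}
    |\nabla\Psi(u)|\le e_\eps,\qquad
    |\partial_t\Psi(u)|^2\le2e_\eps\,\eps|\partial_tu|^2,\qquad
    \bigl|\Psi(u)-\tfrac\sigma2u\bigr|\le C\bigl(\sqrt{W(u)}+W(u)\bigr).
\end{equation}
A \emph{phase} is a $BV$ section $\chi$ with $|\chi|=1$ whose jump set $J_\chi$ has locally finite $\Hm^{n-1}$ measure in $\Omega$. By \eqref{eq:Psi}, sections of locally bounded energy converge subsequentially in $L^1_{\rm loc}$ to a phase $\chi$ as $\eps\to0$, and any limit of their energy measures is at least $\Hm^{n-1}\rest J_\chi$. As flat chains mod $2$,
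\begin{equation}\label{eq:jump}
    \partial[J_\chi]=[\Gamma].
\end{equation}
Indeed, choose locally a smooth hypersurface $M$ with boundary $\Gamma$. The function $\chi\one_M$ takes the values $\pm1$, so its jump set, which carries the chain $[J_\chi]+[M]$, is the reduced boundary of a set of finite perimeter.

\subsection{Brakke flows with boundary}

We identify an integral $(n-1)$-varifold with its weight measure $\mu$. We write $[\mu]$ for the mod $2$ chain carried by the set where the density is odd.

\begin{definition}[White \cite{W21}]\label{def:flow}
A family of locally uniformly bounded Radon measures $(\mu_t)$ on $\Omega$ is an \emph{integral Brakke flow with boundary $\Gamma$} if the following two conditions hold.
\begin{enumerate}
    \item For almost every $t$, $\mu_t$ is integral and satisfies \eqref{eq:force}, with $\vec H\in L^2_{\rm loc}(d\mu_t\,dt)$.
    \item For $a<b$ and every compactly supported $C^1$ function $\phi\ge0$,
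    \begin{equation}\label{eq:brakke}
        \mu_b(\phi)-\mu_a(\phi)\le\int_a^b\!\!\int\bigl(\partial_t\phi-\phi|\vec H|^2+\vec H\cdot\nabla\phi\bigr)\,d\mu_t\,dt .
    \end{equation}
\end{enumerate}
The flow is \emph{standard} if, in addition, $\partial[\mu_t]=[\Gamma]$ for almost every $t$, and the flow is smooth in a full space-time neighbourhood of every point at which some tangent flow is a hyperplane or half-hyperplane of multiplicity one.
\end{definition}

The vector $\vec H$ is automatically perpendicular to $\mu_t$ \cite[Chapter 5]{Bra}. Local mass bounds for these flows propagate forward in time, and families with local mass bounds are compact \cite{W21}. We use three further results.

\begin{theorem}[Interior convergence \cite{Ilm,Son,Ton}]\label{thm:interior}
Let $u_i$ be scalar solutions of \eqref{eq:AC} in a ball over a time interval, with $\eps_i\to0$. Suppose that $\sup|u_i|$, $\sup_tE_{\eps_i}(u_i(t))$ and $\iint\eps_i|\partial_tu_i|^2$ are bounded, and that the energy measures converge to $\mu_t$ for every $t$. Then $\xi_{\eps_i}\to0$ in $L^1_{\rm loc}$ in space-time, and $\mu_t$ is integral for almost every $t$.
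\end{theorem}

\begin{theorem}[Local regularity \cite{KT,ST,Gto}]\label{thm:local}
Let $\mu^l$ be integral Brakke flows with boundaries $\Gamma_l$, such that $\partial[\mu^l_t]=[\Gamma_l]$ for almost every $t$ and $\Gamma_l\to\Gamma$ smoothly. Suppose that $\mu^l_t\to\Hm^{n-1}\rest\Sigma$ for $t$ in an open interval, where $\Sigma$ is a smooth properly embedded minimal hypersurface with boundary $\Gamma$, possibly empty. Then, on each compact subset of space-time, $\mu^l$ is a smooth flow of multiplicity one for large $l$, and it converges smoothly to $\Sigma$.
\end{theorem}

This is the sequential form of the $\eps$-regularity theorems of \cite{KT,ST} in the interior and \cite{Gto} at the boundary, followed by Schauder estimates. Their hypothesis that the flow does not vanish is supplied in the interior by the convergence at later times, and at the boundary by $\partial[\mu^l_t]=[\Gamma_l]$.

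\begin{theorem}[{Boundary regularity \cite[Theorem 1]{W21}}]\label{thm:white}
Let $N$ be a compact domain with smooth strictly mean-convex boundary, and let $\Gamma\subset\partial N$. Every standard Brakke flow $(\mu_t)_{t\ge0}$ in $N$ with boundary $\Gamma$ is smooth, with multiplicity one, near each point of $\Gamma\times(0,\infty)$.
\end{theorem}

\section{The model boundary solution as a barrier}\label{sec:barrier}

In this section $\eps=1$ and $\Gamma=\Gamma_0$. We write $x=(w,y)\in\R^2\times\R^{n-2}$, and we let $D=\{0<\theta<2\pi\}\subset\R^2$ be the complement of the closed positive half-line.

We need the following properties of $U$ from \cite[Section 3]{BdPG}. It is a bounded stationary solution, positive in $D$ and zero on the half-line. Its lift under the square map is smooth and odd, with nonzero gradient at the origin, so that
\begin{equation}\label{eq:U-tip}
    U=a_*r^{1/2}\sin(\theta/2)+O(r^{3/2})\qquad\text{for some }a_*>0 .
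\end{equation}
Both $\nabla U$ and $1-|U|$ decay exponentially in the distance to the half-line, and the translates of $U$ along the half-line converge smoothly to $H(w_2)$.

\subsection{The comparison theorem}

\begin{proof}[Proof of Theorem A]
Fix $\theta_0$. For $0\le\alpha\le2\pi$ set
\[
    z\coloneqq\tfrac12\bigl(v(\theta_0+\alpha)-v(\theta_0-\alpha)\bigr),\qquad
    \bar v\coloneqq\tfrac12\bigl(v(\theta_0+\alpha)+v(\theta_0-\alpha)\bigr),
\]
where the variables $(r,y,t)$ are suppressed. We regard $(r,\alpha)$ as polar coordinates on $D$. The function $z$ vanishes at $\alpha=0$. It also vanishes at $\alpha=2\pi$, because $v(\theta_0\pm2\pi)=-v(\theta_0)$. Subtracting the two equations gives
\begin{equation}\label{eq:z}
    \partial_tz-\Delta z=z-z^3-3\bar v^2z .
\end{equation}
By Kato's inequality, $|z|$ is a subsolution of \eqref{eq:AC} over $D$. The same is true of its translates in $(y,t)$, which are uniformly Lipschitz away from $r=0$ by interior estimates for $v$. Hence $Z(w)\coloneqq\sup_{y,t}|z|$ is bounded, is Lipschitz away from the origin, vanishes on both sides of the half-line, and satisfies $-\Delta Z\le Z-Z^3$ weakly in $D$.

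The function $q\coloneqq(Z-U)_+$ therefore satisfies
\[
    -\Delta q\le(1-U^2-UZ-Z^2)\,q\le(1-U^2)\,q-q^3 .
\]
Testing with $q\psi^2$, where $\psi\in C_c^\infty(\R^2\setminus\{0\})$, we get
\[
    \int_D\Bigl(|\nabla(q\psi)|^2-(1-U^2)(q\psi)^2\Bigr)+\int_Dq^4\psi^2\le\int_Dq^2|\nabla\psi|^2 .
\]
The first integral is nonnegative, since $q\psi\in H^1_0(D)$ and $U$ is a positive solution of $-\Delta U=(1-U^2)U$ in $D$. Logarithmic cut-offs at $0$ and at infinity give functions $\psi\to1$ with $\int|\nabla\psi|^2\to0$. As $q$ is bounded, $q\equiv0$. This is the stated inequality. For $\alpha=\pi$ it reads $|v(\theta_0+\pi)|\le U(r,\pi)$.

Suppose that equality holds at some point at time $t_0$. After changing the sign of $v$, we may assume $z=U$ there. By \eqref{eq:z}, the nonnegative function $U-z$ satisfies
\[
    (\partial_t-\Delta)(U-z)=(1-U^2-Uz-z^2-3\bar v^2)(U-z)+3\bar v^2U .
\]
The strong maximum principle gives $z=U$, and then $\bar v=0$, for $t\le t_0$. Thus $v(r,\theta_0+\alpha,y,t)=U(r,\alpha)$ for $t\le t_0$, and for all $t$ by forward uniqueness of bounded solutions.
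\end{proof}

\subsection{The force on the boundary}

For a bounded solution $v$ on $(\R^n\setminus\Gamma_0)\times\R$, with stress tensor $T[v]$, and for $\delta>0$, set
\[
    F_\delta[v]\coloneqq-\int_{\R^2}T[v]\big|_{y=0,\,t=0}\,\nabla\bigl(\zeta(r/\delta)\bigr)\,dw\ \in\R^n .
\]

\begin{proposition}[Sharp force bound]\label{prop:force}
We have $\pi a_*^2/4=\sigma$. There is a function $\omega(\delta)$, tending to zero with $\delta$, such that
\[
    |F_\delta[v]\cdot Y|\le\sigma|Y^\perp|+\omega(\delta)|Y|
\]
for every $v$ as above and every $Y\in\R^n$.
\end{proposition}

\begin{proof}
Let $\delta_l\to0$, let $v_l$ be any sequence of such solutions, and set $h_l(x,t)\coloneqq\delta_l^{-1/2}v_l(\delta_lx,\delta_l^2t)$. By Theorem A and \eqref{eq:U-tip}, a subsequence converges smoothly away from $\Gamma_0$ to a section $h$ with
\[
    \partial_th=\Delta h,\qquad|h|\le a_*r^{1/2}.
\]
For an integer $k\ge0$ consider $c_k\coloneqq r^{-k-1/2}\int_0^{2\pi}h\,e^{-i(k+1/2)\theta}d\theta$. If $r$ is read as the radial variable of $\R^{2k+3}$, then $c_k$ solves the heat equation on $(\R^{2k+3}\setminus\{0\})\times\R^{n-2}\times\R$, and $|c_k|\le Cr^{-k}$. The singularity is removable, since a cut-off at radius $s$ produces an error $O(s^{k+1})$ in the distributional equation. So $c_k$ is an eternal caloric function which is uniformly locally integrable. It is therefore bounded, hence constant, and it vanishes for $k\ge1$. We conclude that
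\[
    h=a\,r^{1/2}\sin\frac{\theta-\theta_0}2,\qquad|a|\le a_* .
\]
Let $\mathbf e=(\cos\theta_0,\sin\theta_0,0)$. A direct computation gives
\[
    \Bigl(\tfrac12|\nabla h|^2I-\nabla h\otimes\nabla h\Bigr)\nabla r=\frac{a^2}{8r}\,\mathbf e .
\]
The gradient terms of $F_\delta$ are invariant under our rescaling, and the potential term is $O(\delta)$. Hence
\begin{equation}\label{eq:F-limit}
    F_{\delta_l}[v_l]\longrightarrow-\frac{\pi a^2}4\,\mathbf e .
\end{equation}

It remains to identify $a_*$. By \eqref{eq:divT}, the vector $F_\delta[U]$ does not depend on $\delta$. As $\delta\to0$ it tends to $-\frac\pi4a_*^2\,\mathbf e_1$, by \eqref{eq:U-tip} and \eqref{eq:F-limit}. As $\delta\to\infty$ it tends to $-\sigma\mathbf e_1$, because the planar stress tensor of $H(w_2)$ is $H'(w_2)^2\,\mathbf e_1\otimes\mathbf e_1$ and $\int(H')^2=\sigma$. Thus $\pi a_*^2/4=\sigma$. Every limit in \eqref{eq:F-limit} is therefore normal to $\Gamma_0$ and has length at most $\sigma$, which proves the inequality.
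\end{proof}

\section{Convergence to mean curvature flow with boundary}\label{sec:flow}

We return to the setting of Section \ref{sec:bundles}. The main result of this section is the following.

\begin{theorem}\label{thm:flow}
Let $\eps_i\to0$, and let $u_i$ be solutions on $(\Omega\setminus\Gamma)\times(0,\infty)$ with energy measures $\mu^i_t$. Suppose that $\sup_{\Omega'}|u_i(t)|$ and $\mu^i_t(\Omega')$ are bounded uniformly in $i$, for $\Omega'\Subset\Omega$ and $t$ in compact subsets of $(0,\infty)$. Then, along a subsequence, $\mu^i_t\to\mu_t$ and $u_i(t)\to\chi(t)$ in $L^1_{\rm loc}$ for every $t>0$, where:
\begin{enumerate}
    \item $(\mu_t)$ is a standard Brakke flow with boundary $\Gamma$;
    \item $\chi(t)$ is a phase, continuous in $t$ with values in $L^1_{\rm loc}$, and $\mu_t\ge\Hm^{n-1}\rest J_{\chi(t)}$;
    \item $[\mu_t]=[J_{\chi(t)}]$ for almost every $t$.
\end{enumerate}
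If \eqref{eq:energy-id} and the energy bounds hold up to $t=0$ and $\mu^i_0\to\mu_0$, then \eqref{eq:brakke} also holds for $a=0$.
\end{theorem}

Throughout the proof we pass to subsequences freely, we often omit the index $i$, and all estimates are on compact subsets of $\Omega\times(0,\infty)$.

\subsection{Compactness and first estimates}

From \eqref{eq:energy-id}, for $\phi=\phi(x)$,
\begin{equation}\label{eq:dissipation}
    \frac d{dt}\int\phi^2e_\eps+\frac12\int\phi^2\eps|\partial_tu|^2\le4\int|\nabla\phi|^2e_\eps .
\end{equation}
So $\iint\eps|\partial_tu|^2$ is locally bounded, and $t\mapsto\mu^i_t(\phi^2)-Ct$ is nonincreasing. By Helly's theorem we may assume that $\mu^i_t\to\mu_t$ for every $t$. By \eqref{eq:Psi} and \eqref{eq:dissipation}, $u_i(t)\to\chi(t)$ for every $t$, and
\begin{equation}\label{eq:time-cont}
    \Bigl(\int\phi^2|\chi(b)-\chi(a)|\Bigr)^2
    \le C\int_a^b\mu_t(\phi^2)\,dt\ \Bigl(\mu_a(\phi^2)+\int_a^b\mu_t(|\nabla\phi|^2)\,dt\Bigr).
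\end{equation}
This proves (2). We may also assume that
\[
    \sigma^{-1}T_\eps\,dx\,dt\rightharpoonup\mathbf T,\qquad
    -\sigma^{-1}\eps\,\partial_tu\,\nabla u\,dx\,dt\rightharpoonup\vec H\,d\mu_t\,dt ,
\]
for a matrix-valued measure $\mathbf T$ and, by the Cauchy--Schwarz inequality, some $\vec H\in L^2_{\rm loc}(d\mu_t\,dt)$.

We record three elementary estimates. Interior parabolic estimates at scale $\eps$ give
\begin{equation}\label{eq:gradient}
    \eps|\nabla u|+\eps^2|\nabla^2u|\le C_\delta\qquad\text{on }\{\rho\ge\delta\eps\}.
\end{equation}
The set $\{\rho<3\eps\}$ has volume $O(\eps^2)$, so the Caccioppoli inequality with a cut-off at scale $\eps$ gives
\begin{equation}\label{eq:core}
    \iint_{\{\rho<2\eps\}}e_\eps\le C\eps .
\end{equation}
Finally, let $0<\beta\le\frac12$, and let $G$ be the odd function with $G(s)=-\beta s/(1-\beta)$ on $[0,1-\beta]$ and $G(s)=s-1$ for $s\ge1-\beta$. Then $GW'\ge0$ everywhere, and $GW'\ge W$ for $|s|\ge1-\beta$. Testing \eqref{eq:AC} with $\eps\phi^2G(u)$, we obtain for almost every $t$
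\begin{equation}\label{eq:tails}
    \int_{\{|u|\ge1-\beta\}}\phi^2e_\eps\le2\beta\int_{\{|u|<1-\beta\}}\phi^2\eps|\nabla u|^2
    +C\eps\int\bigl(\phi^2|\partial_tu|+|\phi\nabla\phi||\nabla u|\bigr).
\end{equation}
The last term is $O(\sqrt\eps)$ whenever the energy and $\int\eps|\partial_tu|^2$ are bounded, and always after integration in time.

\subsection{The first variation at the boundary}

\begin{lemma}\label{lem:first-var}
For every compactly supported $C^1$ vector field $Y(x,t)$,
\begin{equation}\label{eq:first-var}
    \left|\int\nabla Y:d\mathbf T+\iint\vec H\cdot Y\,d\mu_t\,dt\right|\le\int\!\!\int_\Gamma|Y^\perp|\,d\Hm^{n-2}\,dt .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\delta\in(0,1)$ and put $\zeta_\eps\coloneqq\zeta(\rho/(\delta\eps))$. By \eqref{eq:divT},
\begin{equation}\label{eq:cut}
    \iint\zeta_\eps\bigl(T_\eps:\nabla Y-\eps\,\partial_tu\,\nabla u\cdot Y\bigr)=-\iint T_\eps(Y,\nabla\zeta_\eps).
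\end{equation}
By \eqref{eq:core}, removing the factor $\zeta_\eps$ on the left changes that side by $O(\sqrt\eps)$. So it converges to $\sigma$ times the expression to be estimated. On the right we use normal coordinates around $\Gamma$. By \eqref{eq:gradient}, the right side equals
\[
    \int\!\!\int_\Gamma F_i(p,t)\cdot Y(p,t)\,d\Hm^{n-2}dt+O_\delta(\eps),\qquad
    F_i(p,t)\coloneqq-\int_{(T_p\Gamma)^\perp}(T_\eps\nabla\zeta_\eps)(p+w,t)\,dw .
\]
Take any sequence $(p_i,t_i)$ in a compact subset of $\Gamma\times(0,\infty)$. After a rotation, the sections $u_i(p_i+\eps_ix,t_i+\eps_i^2t)$ converge subsequentially, smoothly away from $\Gamma_0$, to a bounded solution $v$ on $(\R^n\setminus\Gamma_0)\times\R$, and $F_i(p_i,t_i)\to F_\delta[v]$. Hence Proposition \ref{prop:force} gives
\[
    |F_i\cdot Y|\le\sigma|Y^\perp|+\omega(\delta)|Y|+o(1)
\]
uniformly. Let $i\to\infty$, and then $\delta\to0$.
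\end{proof}

\begin{lemma}\label{lem:no-mass}
For almost every $t$, $\mu_t(\Gamma)=0$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto the normal plane of $\Gamma$ at the nearest point. Apply \eqref{eq:first-var} to $Y=\phi\,(1-\zeta(\rho/s))\,\rho\nabla\rho$, where $\phi$ is a test function, and let $s\to0$. Then $Y\to0$ uniformly, while $\nabla Y$ is bounded and converges pointwise to $\phi\Pi$ on $\Gamma$ and to $0$ elsewhere. So the measure $\mathbf T:\Pi$ vanishes on $\Gamma\times(0,\infty)$. Since
\[
    T_\eps:\Pi=2e_\eps-\eps|\Pi\nabla u|^2\ge2W(u)/\eps,
\]
the limit of $\eps^{-1}W(u)\,dx\,dt$ does not charge $\Gamma\times(0,\infty)$.

On $\{|u|<\frac12,\ \rho\ge\eps\}$ we have $\eps|\nabla u|^2\le CW(u)/\eps$ by \eqref{eq:gradient}. Together with \eqref{eq:core}, and \eqref{eq:tails} for $\beta=\frac12$, this shows that $d\mu_t\,dt$ is locally bounded by a constant multiple of the limit of $\eps^{-1}W(u)\,dx\,dt$. The lemma follows.
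\end{proof}

\begin{proposition}\label{prop:integral}
The family $(\mu_t)$ is an integral Brakke flow with boundary $\Gamma$.
\end{proposition}

\begin{proof}
Theorem \ref{thm:interior} applies in small balls disjoint from $\Gamma$. By Lemma \ref{lem:no-mass}, it follows that $\xi_\eps\to0$ in $L^1_{\rm loc}(\Omega\times(0,\infty))$ and that $\mu_t$ is integral in $\Omega$ for almost every $t$.

With $\nu=\nabla u/|\nabla u|$ (chosen arbitrarily where $\nabla u=0$) we have $T_\eps=e_\eps(I-\nu\otimes\nu)-\xi_\eps\,\nu\otimes\nu$. Lift the measures $\sigma^{-1}e_\eps\,dx\,dt$ to the Grassmann bundle by means of $\nu^\perp$, pass to the limit, and disintegrate in time. We obtain varifolds $V_t$ of weight $\mu_t$ such that $\int\nabla Y:d\mathbf T=\int\delta V_t(Y)\,dt$. By Lemma \ref{lem:first-var}, almost every $V_t$ satisfies \eqref{eq:force}, and so has locally bounded first variation. Its density is at least one almost everywhere, so by Allard's rectifiability theorem \cite{A72} it is the integral varifold associated with $\mu_t$.

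Since $\xi_\eps\to0$, we have $\sigma^{-1}\eps|\nabla u|^2dx\,dt\rightharpoonup d\mu_t\,dt$. Hence, by the Cauchy--Schwarz inequality,
\[
    \int_a^b\!\!\int\phi|\vec H|^2\,d\mu_t\,dt\le\liminf\frac1\sigma\int_a^b\!\!\int\phi\,\eps|\partial_tu|^2
\]
for $\phi\ge0$, and \eqref{eq:brakke} is the limit of \eqref{eq:energy-id}. Under the last hypothesis of Theorem \ref{thm:flow}, the bound \eqref{eq:dissipation} holds up to $t=0$, and the same argument applies with $a=0$.
\end{proof}

\subsection{The mod 2 boundary}

The next lemma is an interior statement. It is known for critical points \cite{HT} and for well-prepared flows \cite{TT}. We include a proof under our hypotheses. Together with \eqref{eq:jump}, it gives $\partial[\mu_t]=[\Gamma]$.

\begin{lemma}\label{lem:parity}
For almost every $t$, $[\mu_t]=[J_{\chi(t)}]$.
\end{lemma}

\begin{proof}
By Fatou's lemma, for almost every $t$ there is a subsequence along which $\xi_\eps(t)\to0$ in $L^1_{\rm loc}$ and $\eps|\partial_tu(t)|^2dx$ converges to a Radon measure $\lambda$. For $\mu_t$-almost every $x_0\notin\Gamma$, the measure $\mu_t$ has a tangent plane at $x_0$ with integer multiplicity $\Theta$, the phase $\chi(t)$ has traces $\chi^\pm$ on its two sides, and $\lambda(B_s(x_0))=O(s^{n-1})$. We must show that $\Theta$ is odd if and only if $\chi^+\ne\chi^-$.

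Take the tangent plane to be $\{x_n=0\}$ and write $x=(x',x_n)$. By a diagonal choice of dilations about $x_0$, we obtain solutions, at a fixed time and with $\eps\to0$, whose energy measures converge to $\Theta\,\Hm^{n-1}\rest\{x_n=0\}$, and such that
\[
    u\to\chi^\pm\ \text{ on }\{\pm x_n>0\},\qquad\xi_\eps\to0,\qquad\eps|\partial_tu|^2\to0
\]
in $L^1_{\rm loc}$. Testing \eqref{eq:divT} with $x_n\phi\,\mathbf e_n$ gives $\int\phi\,(\eps|\nabla'u|^2-\xi_\eps)\to0$. So $\eps|\nabla'u|^2\to0$ in $L^1_{\rm loc}$.

Let $\psi\in C_c^\infty(-1,1)$ be nonnegative and equal to one on $[-\frac12,\frac12]$, and put $f(x')\coloneqq\int e_\eps\psi\,dx_n$. By \eqref{eq:divT},
\[
    \nabla'f=\Div'\!\int\eps\,\nabla'u\otimes\nabla'u\,\psi\,dx_n-\int\eps\,(\partial_nu\,\psi'+\partial_tu\,\psi)\,\nabla'u\,dx_n ,
\]
and both integrals tend to zero in $L^1_{\rm loc}$. Allard's strong constancy lemma \cite[1.(4)]{A86} states that nonnegative functions, bounded in $L^1$, whose gradients have this form approach constants in $L^1_{\rm loc}$. Thus $f\to\sigma\Theta$ in $L^1_{\rm loc}$.

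Fix a small $\beta$. By Chebyshev's inequality and \eqref{eq:tails}, we can choose vertical segments $\{x_i'\}\times[-1,1]$ along which the following hold:
\begin{itemize}
    \item $\int e_\eps\to\sigma\Theta$, and $\int_{\{|x_n|\ge1/2\}}e_\eps\to0$;
    \item $\int(|\xi_\eps|+\eps|\nabla'u|^2)\to0$, and $u\to\chi^\pm$ in $L^1$;
    \item $\int_{\{|u|\ge1-\beta\}}e_\eps\le C\beta$, with $C$ independent of $\beta$.
\end{itemize}
In particular $u\to\chi^\pm$ at the two endpoints. For large $i$, $\partial_nu$ does not vanish where $|u|\le1-\beta$. Otherwise, by \eqref{eq:gradient}, we would have $W(u)/\eps-\eps|\partial_nu|^2/2\ge c/\eps$ on an interval of length $c\eps$, contradicting the second property. So $\{|u|<1-\beta\}$ consists of $k_i$ intervals, on each of which $u$ passes monotonically between $\pm(1-\beta)$, and $k_i$ is odd exactly when $\chi^+\ne\chi^-$. By the second property again, the integral of $e_\eps$ over these intervals is $2k_i\Psi(1-\beta)+o(1)$. Hence
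\[
    |2k_i\Psi(1-\beta)-\sigma\Theta|\le C\beta+o(1).
\]
For small $\beta$ this forces $k_i=\Theta$.
\end{proof}

\subsection{Unit regularity and conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
It remains to check the last condition of Definition \ref{def:flow}. Suppose that parabolic dilations $\mu^l$ about $(p,t_0)$ converge, for negative times, to a hyperplane or half-hyperplane $Q$ of multiplicity one. By the compactness theorem we may assume that they converge for all $t\in\R$ to an integral Brakke flow $\mu^\infty$, with boundary $T_p\Gamma$ if $p\in\Gamma$ and without boundary otherwise. The estimate \eqref{eq:time-cont} is scale invariant. So the dilated phases converge to phases $\chi^\infty(t)$, continuous in $t$, with $\mu^\infty_t\ge\Hm^{n-1}\rest J_{\chi^\infty(t)}$.

By a diagonal argument, the pair $(\mu^\infty,\chi^\infty)$ is itself a limit of solutions away from its boundary. Lemma \ref{lem:parity} therefore shows that $J_{\chi^\infty(t)}=Q$ for almost every $t<0$. By \eqref{eq:jump}, the boundary of $Q$ is the boundary of the flow.

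The set $Q$ is convex. Comparison with large shrinking spheres disjoint from $Q$ shows that $\spt\mu^\infty_t\subset Q$ for all $t$. Hence $\chi^\infty(t)$ is parallel away from $Q$, and by continuity it does not depend on $t$. This gives $\mu^\infty_t\ge\Hm^{n-1}\rest Q$. The mean curvature of $\mu^\infty_t$ is both tangent and perpendicular to $Q$, so it vanishes, and \eqref{eq:brakke} gives the opposite inequality. Thus $\mu^\infty$ is the static flow $Q$ for all $t\in\R$. By Theorem \ref{thm:local}, $\mu^l$ is smooth in a full neighbourhood of the space-time origin for large $l$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The initial energy measures converge to $\Hm^{n-1}\rest M$, the energy is nonincreasing, and $|u_\eps|\le1$. So Theorem \ref{thm:flow} applies up to $t=0$. As $t\to0$ we have $\chi(t)\to\one_M$ by \eqref{eq:time-cont}, and hence $\mu_t\to\Hm^{n-1}\rest M$ by lower semicontinuity and \eqref{eq:brakke}.

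In the mean-convex case, the nearby outer parallel hypersurfaces of $\partial N$ are strictly mean-convex and disjoint from $\Gamma$. By the avoidance principle for Brakke flows the limit stays in $N$, and Theorem \ref{thm:white} applies.
\end{proof}

\begin{proof}[Proof of Theorem C]
The maximum principle gives $|u|\le1$. Use the stationary form of \eqref{eq:cut} with $\delta=1$ and $Y=x$; a cut-off at infinity is harmless because the energy is finite. The right side is at most $C(\Gamma)$ by \eqref{eq:gradient}, and $\tr T_\eps\ge(n-2)e_\eps$. Together with \eqref{eq:core}, this bounds $E_\eps(u)$.

By Theorem \ref{thm:flow}, every limit is a static standard Brakke flow, with $\vec H=0$. Its support is compact \cite[Theorem 1.2]{GL}, and hence lies in the convex hull of $\Gamma$. The last assertion follows from Theorem \ref{thm:white}.
\end{proof}

\section{Preliminaries for the Morse theory}\label{sec:prelim}

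From now on $3\le n\le7$, and $(N,\Gamma)$ satisfies (I) or (II).

\subsection{Geometric set up and the semiflow}\label{ss:semiflow}

Let $d\coloneqq\dist(\cdot,N)$. Choose $d_0,c_0>0$ such that $d$ is smooth and $\Delta d\ge2c_0$ on $\{0<d\le d_0\}$, and set $\Omega\coloneqq\{d<d_0\}$. The holonomy of $\L$ along a loop is given by its mod $2$ linking number with $\Gamma$. Since $\Gamma$ bounds in $N$, the bundle is trivial over $\R^n\setminus N$. This set is connected, because the outermost boundary point of a bounded component would violate mean convexity. Fix a parallel unit section $\one$ on it. Every compact embedded hypersurface $\Sigma\subset\Omega$ with $\partial\Sigma=\Gamma$ is then the jump set of a unique phase $\one_\Sigma$ equal to $\one$ near $\partial\Omega$.

We modify $W$ outside $[-2,2]$ so that it is smooth and even, $W''\ge1$ on $[1,\infty)$, and $W''$ is constant near infinity. Let
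\[
    \X\coloneqq\{u\in H^1(\Omega\setminus\Gamma,\L):u=\one\text{ on }\partial\Omega\}.
\]
The Dirichlet Laplacian on sections has compact resolvent, and $W'$ is Lipschitz. So \eqref{eq:AC} defines a continuous global semiflow $\Phi_t=\Phi_t^\eps$ on $\X$, for which $E_\eps$ is a coercive strict Lyapunov function. Critical points satisfy $|u|\le1$. Both \eqref{eq:energy-id} and \eqref{eq:tails} hold for functions $\phi$ which do not vanish on $\partial\Omega$, since $\partial_tu$ and $G(u)$ vanish there.

\begin{lemma}\label{lem:collar}
Let $\eps_i\to0$.
\begin{enumerate}
    \item Let $u_i\in\X$ have bounded energy, and let $t_1>0$. Then $|\Phi_tu_i|\le1+\eps_i^2$ for $t\ge t_1$ and large $i$. There is a neighbourhood of $\partial\Omega$, depending only on $t_1$, in which $\Phi_tu_i\to\one$ and the energy of $\Phi_tu_i$ tends to zero, for each $t\ge t_1$.
    \item If $u_i\in\X$ are critical points, then $E_{\eps_i}(u_i)$ is bounded, and every limit of the energy measures is supported in $N$.
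\end{enumerate}
\end{lemma}

In particular, Theorem \ref{thm:flow} applies to the flows in (1), and no energy is lost at $\partial\Omega$.

\begin{proof}
The function $q=(|u|-1)_+$ satisfies $\partial_tq\le\Delta q-\eps^{-2}q$. Hence $\sup q(t)\le Ct^{-n/4}e^{-t/\eps^2}\|q(0)\|_{L^2}$, which gives the first claim.

Choose $\lambda>0$ so small that $c_0H'+\lambda W''(H)$ is bounded below by a positive constant. For small $\kappa>0$ and for $t_0>0$, consider, in the frame $\one$,
\[
    \underline u\coloneqq H\Bigl(\frac{d-\ell(t)}\eps\Bigr)-\lambda\eps,\qquad\ell(t)\coloneqq d_0+\kappa-c_0(t-t_0),
\]
on $\{\kappa/2<d<d_0\}$, for those $t\ge t_0$ with $\ell(t)\ge\kappa$. For small $\eps$,
\[
    \partial_t\underline u-\Delta\underline u+\frac{W'(\underline u)}{\eps^2}\le-\frac{c_0H'+\lambda W''(H)}\eps+O(1)<0 .
\]
At time $t_0$ and on $\{d=\kappa/2\}$ we have $\underline u\le-1-\lambda\eps/2\le u$, and on $\partial\Omega$ we have $\underline u<1=u$. By comparison,
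\begin{equation}\label{eq:collar}
    |u-1|\le2\lambda\eps\qquad\text{where }d\ge\ell(t)+\kappa .
\end{equation}
Choosing $\kappa$ small in terms of $t_1$ and varying $t_0$, we obtain \eqref{eq:collar} in a fixed neighbourhood of $\partial\Omega$ for all $t\ge t_1/2$. In a slightly smaller neighbourhood, the time integral of the energy tends to zero by \eqref{eq:tails}. By \eqref{eq:dissipation}, so does the energy at each time $t\ge t_1$. This proves (1).

For critical points we already know that $|u|\le1$, so \eqref{eq:collar} holds on $\{d\ge2\kappa\}$ without any energy bound. Elliptic estimates at scale $\eps$ then give $|\nabla u|\le C$ on $\partial\Omega$. The argument with $Y=x$ in the proof of Theorem C now has an additional boundary term of size $O(\eps)$, and it bounds the energy. Since $\kappa$ is arbitrary, \eqref{eq:tails} shows that limit measures are supported in $N$.
\end{proof}

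\subsection{Critical sections of bounded index}

\begin{proposition}\label{prop:compact}
Let $\eps_i\to0$, and let $u_i\in\X$ be critical points of Morse index at most $k$. Along a subsequence, there is $\Sigma\in\Pc_k$ such that $u_i\to\one_\Sigma$ in $L^1$ and $E_{\eps_i}(u_i)\to\Hm^{n-1}(\Sigma)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:collar} and Theorem \ref{thm:flow}, the energy measures converge to a static standard Brakke flow $\mu$ whose support $\Sigma$ lies in $N$. Since the index is bounded and $n\le7$, $\Sigma\setminus\Gamma$ is a smooth embedded minimal hypersurface, on which the multiplicity is locally constant \cite{TW,Gua}; see \cite[Corollary 1.3]{GL}.

We claim that $\mu$ is smooth, with multiplicity one, near $\Gamma$. In case (I) this is Theorem \ref{thm:white}. In case (II), fix $p\in\Gamma$ and apply \eqref{eq:force} to smooth approximations of $Y=(x-p)/\max\{|x-p|,s\}^2$. The tangential divergence of $Y$ equals $2/s^2$ in $B_s(p)$ and is nonnegative outside it. Therefore
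\[
    \frac{2\mu(B_s(p))}{s^2}\le\int_\Gamma\frac{|(x-p)^\perp|}{|x-p|^2}\,d\Hm^1<3\pi ,
\]
since the integral is the length of the radial projection. So the density of $\mu$ at $p$ is less than $3/2$. By \cite[Theorem 1.4]{GL}, for $n=3$ and bounded index, every tangent cone at $p$ is a sum of an odd number of half-planes, counted with multiplicity. It is thus a single half-plane, and the claim follows because the flow is standard.

There are no closed minimal hypersurfaces in $\R^n$, so every component of $\Sigma$ meets $\Gamma$ and has multiplicity one. By Theorem \ref{thm:flow}(3), the limit phase is $\one_\Sigma$.

Finally, take a normal field with compact support in $\Sigma\setminus\Gamma$, and extend it to a vector field $Y$ which is constant along short normal segments. As $u_i$ is critical, the Hessian of $E_{\eps_i}$ in the direction $\nabla_Yu_i$ equals the second inner variation along $Y$. This converges to the second variation of the area of $\Sigma$, plus the term $\int_\Sigma(\nu\cdot\nabla_\nu Y)^2$, which vanishes here \cite{Le,Gas}. That computation uses only the weak limits of $\eps\nabla u\otimes\nabla u$ and $W(u)/\eps$, so it is valid for sections. Applying it on a finite-dimensional space of such fields gives $\ind\Sigma\le k$.
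\end{proof}

\subsection{The Conley index}\label{ss:conley}

Fix $\eps$. We use the Conley index in Rybakowski's form for parabolic equations \cite[Chapters I--III]{Ryb}. It applies because the resolvent is compact, so that closed bounded subsets of $\X$ are admissible.

A compact invariant set $S$ is \emph{isolated} if it is the set of all points on complete orbits in some closed bounded neighbourhood $Z$ of $S$. Suppose that $Z^-\subset Z\setminus S$ is closed and positively invariant relative to $Z$, and that every orbit leaving $Z$ first meets $Z^-$. Then $(Z,Z^-)$ is an \emph{index pair}, and the index $h(S)$ is the pointed homotopy type of $Z/Z^-$. Let $p(S)$ be the Poincar\'e polynomial, in a variable $z$, of its reduced homology with coefficients in $\Z_2$. We use the following properties.
\begin{itemize}
    \item The index is invariant under continuation, and $p$ is additive over disjoint unions.
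    \item A nondegenerate critical point of Morse index $j$ has $p=z^j$.
    \item If $M_1,\dots,M_l$ is a Morse decomposition of $S$, then
    \begin{equation}\label{eq:morse-eq}
        \sum_ip(M_i)=p(S)+(1+z)Q(z),
    \end{equation}
    where $Q$ has nonnegative coefficients.
\end{itemize}

The set $\mathcal A$ of all points on bounded complete orbits is compact. Since $W'$ is a bounded perturbation of a positive multiple of the identity, continuation to a linear equation gives $p(\mathcal A)=1$. Near each critical point, a Lyapunov--Schmidt reduction in $H^1\cap L^\infty$ identifies the critical points of $E_\eps$ with those of a smooth function of finitely many variables. So, by Sard's theorem, almost every number is a regular value. For regular values $a<b$, let $M(a,b)$ be the set of points on complete orbits in $\{a<E_\eps<b\}$. Any finite set of regular values cuts out a Morse decomposition of $\mathcal A$ by such sets.

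\begin{lemma}\label{lem:high}
If every critical point in an isolated invariant set $S$ has Morse index greater than $k$, then $p(S)$ is divisible by $z^{k+1}$.
\end{lemma}

\begin{proof}
Replace $E_\eps$ by $E_\eps-\int gu$, where $g$ is a small $L^2$ section. By the Sard--Smale theorem, $g$ can be chosen so that all critical points are nondegenerate. The set $S$ continues to a set $S_g$ with the same index. The critical points in $S_g$ are finite in number and form a Morse decomposition of $S_g$. By compactness they are close to critical points in $S$, so their Morse indices exceed $k$. Now apply \eqref{eq:morse-eq}.
\end{proof}

\section{Morse inequalities for Plateau's problem}\label{sec:morse}

In this section we deduce Theorem D from the following local result, whose proof occupies Section \ref{sec:index}. Given a Plateau solution $\Sigma$ of area $c$ and a number $\eta>0$, set
\[
    \Uc_\eps(\Sigma)\coloneqq\bigl\{u\in\X:\|u-\one_\Sigma\|_{L^1}\le\eta,\ E_\eps(u)\le c+\eta\bigr\}.
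\]

\begin{proposition}[The index of a Plateau solution]\label{prop:index}
Let $\Sigma$ be a nondegenerate Plateau solution of area $c$ and Morse index $j$. There is $\eta>0$ with the following properties.
\begin{enumerate}
    \item If $\eps_i\to0$ and $u_i\in\Uc_{\eps_i}(\Sigma)$ are critical points, then $u_i\to\one_\Sigma$ in $L^1$ and $E_{\eps_i}(u_i)\to c$.
    \item Let $\delta$ be small, and let $\eps$ be small depending on $\delta$. For regular values $a\in[c-2\delta,c-\delta]$ and $b\in[c+\delta,c+2\delta]$, the set
    \[
        S_\Sigma\coloneqq M(a,b)\cap\Uc_\eps(\Sigma)
    \]
    is invariant, open and closed in $M(a,b)$, and $h(S_\Sigma)$ is a pointed $j$-sphere.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem D]
\emph{Finiteness.} By Proposition \ref{prop:index} and Lemma \ref{lem:high}, every $\Sigma\in\Pc_k$ is a limit, in $L^1$ and in energy, of critical sections of index at most $k$. Suppose that $\Sigma_1,\Sigma_2,\dots\in\Pc_k$ are distinct. A diagonal argument and Proposition \ref{prop:compact} give a subsequence and some $\Sigma\in\Pc_k$ such that $\one_{\Sigma_l}\to\one_\Sigma$ and the areas converge. For each fixed large $l$, the critical sections converging to $\Sigma_l$ eventually lie in $\Uc_\eps(\Sigma)$. By Proposition \ref{prop:index}(1) they converge to $\one_\Sigma$. So $\Sigma_l=\Sigma$ for all large $l$, a contradiction.

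\emph{The inequalities.} Choose $\delta$ so small that Proposition \ref{prop:index} applies to every $\Sigma\in\Pc_k$, and distinct areas of elements of $\Pc_k$ differ by more than $4\delta$. For small $\eps$, choose regular values $a,b$ as in that proposition around each of these areas. They cut out a Morse decomposition of $\mathcal A$.

The sets $S_\Sigma$, $\Sigma\in\Pc_k$, are open and closed subsets of the Morse sets. For small $\eps$ they are pairwise disjoint: otherwise two of them would share a critical point, contrary to Proposition \ref{prop:index}(1). By Proposition \ref{prop:compact}, for small $\eps$ they contain every critical point of index at most $k$. So Lemma \ref{lem:high} applies to what is left of each Morse set, and \eqref{eq:morse-eq} becomes
\[
    \sum_{j=0}^km_jz^j+O(z^{k+1})=1+(1+z)Q(z).
\]
Divide by $1+z$ and compare the coefficients of $z^k$. This shows that $\sum_{j\le k}(-1)^{k-j}m_j-(-1)^k$ is a coefficient of $Q$, and hence nonnegative.
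\end{proof}

\section{Computation of the local index}\label{sec:index}

Fix a nondegenerate Plateau solution $\Sigma$ of area $c$ and index $j$. In this section $\|\cdot\|$ is the $L^1$ norm and $\Uc_\eps=\Uc_\eps(\Sigma)$. The underlying picture is that of White's local minimax theorem \cite{W94} and of its use in \cite{MMN}. Here the flow takes the place of their regularity theory for constrained minimisers.

\subsection{Graphs over the solution}

Let $\mathcal G$ be the space of $C^{2,1/2}$ normal fields on $\Sigma$ which vanish on $\Gamma$. For small $f\in\mathcal G$, the graph $\Sigma_f=\{x+f(x):x\in\Sigma\}\subset\Omega$ is embedded and has boundary $\Gamma$. Let $A(f)$ be its area and put $\one_f\coloneqq\one_{\Sigma_f}$. Let $P$ be the $L^2$ projection onto the $j$-dimensional negative eigenspace $V$ of the second variation. Let $K\coloneqq\{f\in\mathcal G:\|f\|_{C^{2,1}}\le r_0\}$. It is compact and convex.

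\begin{lemma}\label{lem:graphs}
For small $r_0$ there are a constant $C_0\ge1$, a ball $V_0\subset V$ centred at $0$ and containing $P(K)$, and a smooth map $\gamma\colon V_0\to\mathcal G$ with $\gamma(0)=0$ and $P\gamma(x)=x$, such that:
\begin{enumerate}
    \item $A\circ\gamma$ decreases along rays, and $c-C_0|x|^2\le A(\gamma(x))\le c-|x|^2/C_0$;
    \item for $f\in K$, $A$ is nonincreasing along the segment from $f$ to $\gamma(Pf)$; in particular $A(f)\ge c-C_0|Pf|^2$;
    \item $|Pf-Pf'|\le C_0\|\one_f-\one_{f'}\|$ for $f,f'\in K\cup\gamma(V_0)$;
    \item for $f\in K$, $\Sigma_f$ is minimal only if $f=0$, and $\Sigma_f$ meets every sphere centred at the origin in a null set.
\end{enumerate}
\end{lemma}

\begin{proof}
By nondegeneracy, $D^2A(0)$ is coercive in $H^1$ on $\ker P$, and the same holds for $D^2A(f)$ when $f$ is small in $C^1$. So $A$ is strictly convex near $0$ on each fibre of $P$. The implicit function theorem gives its minimiser $\gamma(x)=x+O(|x|^2)$ on the fibre over $x$. This proves (1) and (2). The phases $\one_f$ and $\one_{f'}$ differ exactly between the two graphs, which gives (3). The first part of (4) follows from the inverse function theorem. For the second, the squared distance to the origin has positive Laplacian on $\Sigma_f$, since the mean curvature is small. So its level sets are null.
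\end{proof}

To a small $f\in\mathcal G$ we associate the section
\[
    \iota_\eps(f)\coloneqq\min\Bigl\{1,\frac{H(\dist(\cdot,\Sigma_f)/\eps)}{H(\eps^{-1/2})}\Bigr\}\,\one_f\in\X .
\]
The map $\iota_\eps$ is continuous. The graphs have tubular neighbourhoods of uniform size, so
\begin{equation}\label{eq:iota}
    \|\iota_\eps(f)-\one_f\|+|E_\eps(\iota_\eps(f))-A(f)|\to0\qquad\text{uniformly in }f\text{ as }\eps\to0 .
\end{equation}

By \eqref{eq:Psi} there is $C_1$ such that, whenever $E_\eps(u)\le c+1$,
\begin{equation}\label{eq:travel}
    \|\Phi_tu-u\|\le C_1\sqrt{t\,\bigl(E_\eps(u)-E_\eps(\Phi_tu)\bigr)}+C_1\sqrt\eps .
\end{equation}
We fix a time $s>0$ with $C_0C_1\sqrt{2sC_0}\le\frac12$.

\subsection{Regularisation by the flow}

\begin{lemma}\label{lem:regularise}
There is $\eta\in(0,1)$ with the following property. If $\eps_i\to0$ and $u_i\in\Uc_{\eps_i}$, then along a subsequence there is a smooth mean curvature flow $\Sigma_{f(t)}$, with $f(t)\in K$, such that
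\[
    \Phi_tu_i\to\one_{f(t)}\ \text{ in }L^1,\qquad E_{\eps_i}(\Phi_tu_i)\to A(f(t)),\qquad\text{for }t\in[s/2,2s].
\]
\end{lemma}

\begin{proof}
Suppose that the conclusion fails for $\eta=1/l$, for every $l\ge2$. By Theorem \ref{thm:flow} and Lemma \ref{lem:collar}, the offending sequences have limit flows $\mu^l$ which are not flows of graphs in $K$ on $[s/2,2s]$. For $t\ge s/4$ these flows are supported in a fixed compact subset of $\Omega$. By Theorem \ref{thm:local}, it suffices to show that a subsequence of $\mu^l$ converges to the static flow $\Sigma$ for $t>0$.

By a diagonal argument, a subsequential limit $(\mu_t)$ of $\mu^l$ is the limit flow of sections $u_l$ with $\eps_l\to0$, $u_l\to\one_\Sigma$ and $E_{\eps_l}(u_l)\le c+1/l$. By lower semicontinuity, their initial energy measures converge to $\mu_0=\Hm^{n-1}\rest\Sigma$. Let $\chi(t)$ be the limit phase.

Let $d_\Sigma\coloneqq\dist(\cdot,\Sigma)$. Let $\phi\in C^{1,1}(\overline\Omega)$ be equal to $d_\Sigma^2/2$ near $\Sigma$, positive elsewhere, and constant near $\partial\Omega$. We claim that
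\begin{equation}\label{eq:trace}
    \tr_Q\nabla^2\phi\ge-C\phi\qquad\text{almost everywhere, for every hyperplane }Q .
\end{equation}
This needs proof only near $\Sigma$. Where the nearest point is interior, the eigenvalues of $\nabla^2\phi$ are $1$ and $-\kappa_md_\Sigma/(1-\kappa_md_\Sigma)$, where $\kappa_m$ are the principal curvatures. The latter eigenvalues add up to $O(d_\Sigma^2)$ because $\Sigma$ is minimal. Where the nearest point lies on $\Gamma$, two eigenvalues equal $1$ and the others are $O(d_\Sigma)$. In both cases \eqref{eq:trace} follows.

Since $\nabla\phi=0$ on $\Gamma$, we obtain from \eqref{eq:energy-id}, \eqref{eq:force} and \eqref{eq:trace}, after mollifying $\phi$,
\[
    \mu_t(\phi)\le\mu_0(\phi)+\int_0^t\!\!\int\vec H\cdot\nabla\phi\,d\mu_{t'}\,dt'\le C\int_0^t\mu_{t'}(\phi)\,dt' .
\]
By Gronwall's inequality, $\spt\mu_t\subset\Sigma$ for all $t$. So $\chi(t)$ is parallel away from $\Sigma$. It is continuous up to $t=0$ by \eqref{eq:travel}, and hence equals $\one_\Sigma$. Therefore $\mu_t\ge\Hm^{n-1}\rest\Sigma$, and equality holds because the total mass is at most $c$.
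\end{proof}

We fix this $\eta$ from now on.

\begin{corollary}\label{cor:slow}
Let $\eps_i\to0$ and $u_i\in\Uc_{\eps_i}$.
\begin{enumerate}
    \item If $E_{\eps_i}(u_i)-E_{\eps_i}(\Phi_su_i)\to0$, then $u_i\to\one_\Sigma$ in $L^1$ and $E_{\eps_i}(u_i)\to c$.
    \item If $E_{\eps_i}(\Phi_su_i)-E_{\eps_i}(\Phi_{2s}u_i)\to0$, then $E_{\eps_i}(\Phi_{2s}u_i)\to c$.
\end{enumerate}
\end{corollary}

\begin{proof}
The limit flow has constant area on $[s/2,s]$ in the first case, and on $[s,2s]$ in the second. On that interval it is minimal, so $f(t)=0$ by Lemma \ref{lem:graphs}(4). In the first case we then use \eqref{eq:travel}.
\end{proof}

\subsection{Interpolation}

The next lemma plays the role of the interpolation theorems of Almgren--Pitts theory. Choose $R$ with $\Omega\subset B_R$. For $u,v\in\X$ and $-2\eps\le\ell\le R$, set
\[
    I_\ell(u,v)\coloneqq v+\zeta\Bigl(\frac{|x|-\ell}\eps\Bigr)(u-v).
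\]
This is a path in $\X$ from $u$ to $v$, which depends continuously on $(u,v,\ell)$.

\begin{lemma}\label{lem:interpolate}
Let $\eps_i\to0$ and $f\in K$. Suppose that $u_i,v_i\in\X$ both converge to $\one_f$ in $L^1$, with energies converging to $A(f)$. Then
\[
    \limsup_{i\to\infty}\ \sup_\ell E_{\eps_i}\bigl(I_\ell(u_i,v_i)\bigr)\le A(f).
\]
\end{lemma}

\begin{proof}
By lower semicontinuity, both energy measures converge to $\Hm^{n-1}\rest\Sigma_f$, which does not charge spheres about the origin. Let $\ell_i$ be a convergent sequence, and let $L_i\coloneqq\{\ell_i+\eps_i\le|x|\le\ell_i+2\eps_i\}$. The energy of $I_{\ell_i}(u_i,v_i)$ outside $L_i$ is at most $A(f)+o(1)$. Since $\sqrt W$ is Lipschitz, its energy density in $L_i$ is at most
\[
    C\bigl(e_{\eps_i}(u_i)+e_{\eps_i}(v_i)+\eps_i^{-1}|u_i-v_i|^2\bigr).
\]
The integrals of the first two terms tend to zero.

For the third, note that $|u_i-v_i|^2\le Cg_i$, where $g_i\coloneqq|\Psi(u_i)-\Psi(v_i)|$, extended by zero outside $\Omega$. By \eqref{eq:Psi}, $g_i\to0$ in $L^1$ and $|\nabla g_i|\le e_{\eps_i}(u_i)+e_{\eps_i}(v_i)$. For all $\lambda,\kappa>0$,
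\[
    \int_{\partial B_\lambda}g_i\le\frac1\kappa\int g_i+\int_{\{\lambda<|x|<\lambda+\kappa\}}|\nabla g_i| .
\]
Letting $i\to\infty$ and then $\kappa\to0$, we see that the left side tends to zero uniformly in $\lambda$. Hence $\eps_i^{-1}\int_{L_i}g_i\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:index}}

Part (1) is a special case of Corollary \ref{cor:slow}(1). We prove (2) in five steps. We write $E=E_\eps$ and $\iota=\iota_\eps$. The symbol $o(1)$ denotes a quantity which tends to zero uniformly as $\eps\to0$ with $\delta$ fixed.

\medskip
\noindent\textbf{Step 1: An index pair.}
By Corollary \ref{cor:slow}(1), if $\delta<\eta/2$ and $\eps$ are small enough, then
\begin{equation}\label{eq:no-cross}
    \text{no }u\in\X\text{ satisfies}\quad\|u-\one_\Sigma\|=\eta,\quad E(u)\le b,\quad E(\Phi_su)\ge a .
\end{equation}
So orbits in $M(a,b)$ do not meet the sphere $\|u-\one_\Sigma\|=\eta$, and $S_\Sigma$ is invariant, open and closed in $M(a,b)$. As in \cite{Sal}, set
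\[
    Z\coloneqq\{u\in\Uc_\eps:E(u)\le b,\ E(\Phi_su)\ge a\},\qquad
    Z^-\coloneqq\{u\in Z:E(\Phi_su)=a\}.
\]
Then $Z$ is an isolating neighbourhood of $S_\Sigma$. By \eqref{eq:no-cross}, an orbit can leave $Z$ only through $Z^-$. Since $a$ is a regular value, it leaves as soon as it reaches $Z^-$. Thus $(Z,Z^-)$ is an index pair.

Let $q\colon\{E\le b\}\to Z/Z^-$ be the quotient map on $Z$, extended by the base point elsewhere. It is continuous. Indeed, its domain is the union of $Z$ and the closed subset where $E\circ\Phi_s\le a$ or $\|u-\one_\Sigma\|\ge\eta$, and by \eqref{eq:no-cross} these two sets meet in $Z^-$. Note that $q$ sends $\{E\le a\}$ to the base point.

By Corollary \ref{cor:slow}(2), there is $\kappa>0$, independent of small $\eps$, such that
\begin{equation}\label{eq:gap}
    E\circ\Phi_{2s}\le b-\kappa\ \text{ on }Z,\qquad E\circ\Phi_{2s}\le a-\kappa\ \text{ on }Z^- .
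\end{equation}
Otherwise there would be a sequence whose energy drop on $[s,2s]$ tends to zero while its energy stays at distance at least $\delta-o(1)$ from $c$.

\medskip
\noindent\textbf{Step 2: Projection onto graphs.}
There is a continuous map $\pi\colon\Uc_\eps\to K$ such that
\begin{equation}\label{eq:pi}
    \|\Phi_{2s}u-\one_{\pi(u)}\|+|E(\Phi_{2s}u)-A(\pi(u))|=o(1).
\end{equation}
Indeed, by Lemma \ref{lem:regularise}, each $u$ admits some $f\in K$ with this property, and the same $f$ works in a neighbourhood of $u$. Combine these choices with a partition of unity. The map $f\mapsto\one_f$ is continuous and injective on the compact set $K$. So the graphs combined at any one point are $o(1)$-close to each other in $\mathcal G$, and their convex combination satisfies \eqref{eq:pi}.

\medskip
\noindent\textbf{Step 3: Two maps.}
Put $\tau\coloneqq\sqrt{3C_0\delta}$ and $\tau'\coloneqq\sqrt{\delta/(2C_0)}$, and let $B\subset V$ be the closed ball of radius $\tau$. For small $\delta$ and $\eps$ we have $B\subset V_0$ and $\iota\gamma(B)\subset\Uc_\eps$. By Lemma \ref{lem:graphs}(1) and \eqref{eq:iota},
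\begin{equation}\label{eq:disc}
    E(\iota\gamma(x))\le c+o(1)\ \text{ on }V_0,\qquad
    E(\iota\gamma(x))\le c-3\delta+o(1)<a\ \text{ if }|x|\ge\tau .
\end{equation}
So $q\circ\iota\circ\gamma$ induces a pointed map
\[
    \mathsf i\colon B/\partial B\to Z/Z^- .
\]
By Lemma \ref{lem:graphs}(2) and \eqref{eq:pi},
\begin{equation}\label{eq:far}
    u\in\Uc_\eps,\quad E(\Phi_su)\le a\qquad\Longrightarrow\qquad|P\pi(u)|\ge\tau' .
\end{equation}
Let $\varrho(x)\coloneqq\tau x/\max\{|x|,\tau'\}$. By \eqref{eq:far}, $\varrho\circ P\circ\pi$ sends $Z^-$ to $\partial B$, and so it induces a pointed map
\[
    \mathsf p\colon Z/Z^-\to B/\partial B .
\]
We show that $\mathsf i$ and $\mathsf p$ are homotopy inverse to each other. When $j=0$, the sets $\partial B$ and $Z^-$ are empty, and the quotients are formed by adding a base point.

\medskip
\noindent\textbf{Step 4: $\mathsf p\circ\mathsf i$ is homotopic to the identity.}
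For $x\in B$ put $u=\iota\gamma(x)$ and $g(x)\coloneqq P\pi(u)$. If $u\notin Z$, then $E(\Phi_su)<a$, so $\varrho(g(x))\in\partial B$ by \eqref{eq:far}. Hence $\mathsf p\circ\mathsf i$ is induced by $\varrho\circ g$.

By \eqref{eq:disc}, \eqref{eq:pi} and Lemma \ref{lem:graphs}(2), we have $E(u)-E(\Phi_{2s}u)\le C_0|g(x)|^2+o(1)$. Lemma \ref{lem:graphs}(3), \eqref{eq:travel} and the choice of $s$ then give
\[
    |g(x)-x|\le C_0\|\one_{\pi(u)}-\one_{\gamma(x)}\|\le\tfrac12|g(x)|+o(1).
\]
For $x\in\partial B$ we have $|g(x)|\ge\tau'$, so the segment from $g(x)$ to $x$ avoids the origin. Therefore $\varrho\circ g\colon(B,\partial B)\to(B,\partial B)$ has degree one.

\medskip
\noindent\textbf{Step 5: $\mathsf i\circ\mathsf p$ is homotopic to the identity.}
Move each $u\in Z$ along the following four paths, which depend continuously on $u$. Here $f=\pi(u)$.
\begin{enumerate}[label=(\alph*)]
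    \item Follow the flow from $u$ to $\Phi_{2s}u$.
    \item Follow $I_\ell(\Phi_{2s}u,\iota(f))$ from $\Phi_{2s}u$ to $\iota(f)$.
    \item Follow the image under $\iota$ of the segment from $f$ to $\gamma(Pf)$.
    \item Follow the image under $\iota\circ\gamma$ of the radial segment from $Pf$ to $\varrho(Pf)$.
\end{enumerate}
Along (a) the energy does not increase. Along (b) it is at most $E(\Phi_{2s}u)+o(1)$, by Lemma \ref{lem:interpolate}, \eqref{eq:iota}, \eqref{eq:pi} and the compactness of $K$. The same bound holds along (c), by Lemma \ref{lem:graphs}(2). It also holds along (d) when $|Pf|\le\tau$, because the motion is then outward. When $|Pf|>\tau$, the path (d) stays in $\{|x|\ge\tau\}$, where the energy is below $a$ by \eqref{eq:disc}.

By \eqref{eq:gap}, the whole homotopy therefore stays in $\{E\le b\}$, and we may compose it with $q$. If $u\in Z^-$, then $E\circ\Phi_s\le a$ along (a), and $E\le a$ along (b), (c) and (d). So $Z^-$ is sent to the base point throughout. We obtain a pointed homotopy of $Z/Z^-$ from the identity to $\mathsf i\circ\mathsf p$.

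Hence $h(S_\Sigma)$ is the homotopy type of $B/\partial B$, a pointed $j$-sphere. This completes the proof of Proposition \ref{prop:index}, and with it the proof of Theorem D.\qed

\end{document}
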